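\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\bp}{\mathbf p}
\newcommand{\pf}{\noindent{\it\bfseries Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Propagation speed of the spectral front\\ in Alfv\'en and acoustic wave turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the kinetic equations of weak Alfv\'en and acoustic turbulence, whose spectra reach infinite wave number at a finite time $T$. Dimensional analysis puts the front at $k\sim(T-t)^{-b}$, with $b=1$ and $b=2$ respectively, and a Kolmogorov--Zakharov spectrum behind it. Simulations of wave turbulence have shown steeper spectra since 2000, an effect known as the finite-capacity anomaly. We prove the anomaly for both equations and for all initial data with finite energy and one further finite moment. The front exponent is at least $5/3$ for Alfv\'en waves and at least $2.29$ for acoustic waves. For rapidly decaying data it is at most $2.1$ and $3.02$. We also construct self-similar solutions of the second kind with critical tails. The proofs treat the spectrum as a traveling wave in $\log k$, and use a phase transform and cut-off trajectories of subcritical speed.
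\end{abstract}

\section{Introduction}

We study the kinetic equation of balanced weak Alfv\'en wave turbulence \cite{GNNP},
\begin{equation}\label{alf}
\partial_tn(\bk)=16\int_{\R^2}\frac{(\bk\cdot\bp)^2(\bk\times\bp)^2}{|\bk|^2|\bp|^2|\bp-\bk|^2}\,
n(\bp-\bk)\,[n(\bp)-n(\bk)]\,d\bp ,
\end{equation}
where $\bk\in\R^2$ is the wave vector perpendicular to the mean magnetic field and $n\ge0$ depends only on $t$ and $k=|\bk|$. We also study the isotropic kinetic equation of three-dimensional acoustic turbulence \cite{ZS,ST}, which reads, for test functions $\varphi$,
\begin{align}\label{ac}
\frac d{dt}\int_0^\infty\varphi\, n\,k^2dk=\frac12\int_0^\infty\!\!\int_0^\infty
&k^2q^2(k+q)^2\big[n(k)n(q)-n(k+q)(n(k)+n(q))\big]\nonumber\\
&\times[\varphi(k+q)-\varphi(k)-\varphi(q)]\,dk\,dq .
\end{align}
The numerical factors only fix the unit of time. The energy spectrum is $E=2\pi kn$ for \eqref{alf} and $E=k^3n$ for \eqref{ac}. We put $m=2$ in the first case and $m=1$ in the second. The rate of evolution is set by the moment
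$$Z(t)=\int_0^\infty k^mE(t,k)\,dk .$$

The Kolmogorov--Zakharov (KZ) spectrum $E=k^{-1-m/2}$ carries a constant flux of energy. It has finite capacity, that is, finite energy at large $k$, so the cascade should reach $k=\infty$ at a finite time $T$. The expected form of the approach is
\begin{equation}\label{ss}
E(t,k)=(T-t)^{(1+m)b-1}F\big((T-t)^bk\big),\qquad E(T,k)=Ak^{-\nu},\quad \nu=1+m-\frac1b .
\end{equation}
The classical picture \cite{FS} has the KZ spectrum behind the front, which means $b=2/m$.

Galtier, Nazarenko, Newell and Pouquet \cite{GNNP} found numerically that \eqref{alf} leaves a steeper spectrum. Connaughton and Newell \cite{CN} observed the same for model three-wave kernels; see also the review \cite{NR}. The accepted explanation is that $b$ is an eigenvalue of the equation for $F$. Bell, Grebenev, Medvedev and Nazarenko \cite{BGMN} formulated this eigenvalue problem for \eqref{alf}, asking for the positive profile of fastest decay. Assuming that a profile exists, they showed that its tail is a power law, and they studied it numerically.

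Rigorous results on the exponent concern simpler models. In the Leith model the collision integral is replaced by a porous medium operator, and a phase plane is available \cite{CNaz,GNMSC}. For the related problem of gelation, the kernel $xy$ is solvable \cite{MP}, and the diagonal kernel of large homogeneity was treated in \cite{BNV}. For wave kinetic equations themselves, Escobedo and Vel\'azquez \cite{EV} proved blow-up in the four-wave case, and Soffer and Tran \cite{ST} proved that solutions of \eqref{ac} send energy to $k=\infty$. These works do not give the speed of the front. To our knowledge, neither the anomaly nor the existence of the profile has been proved for any wave kinetic equation.

The obstacle is that the equations are nonlocal and have no phase plane. Xu, Ji, Mei and Yin \cite{XJMY} met the same obstacle for a degenerate diffusion equation with time delay, and determined its spreading speed with two devices. They regard the slope of a monotone profile as a function of its height, so that distances become integrals over heights. They also follow a trajectory of subcritical speed from its edge to its top and freeze it there, which gives a lower solution. Two of our steps, in the variable $\xi=\log k$, resemble these devices. A logistic inequality, integrated over heights, bounds the width of the front (Lemma \ref{phase}), and a cut-off trajectory, frozen at its top like theirs, bounds its speed from below (Lemma \ref{barrier}). Since we have no comparison principle, our cut-off trajectory serves as a test function.

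The purpose of this paper is to prove the anomaly and to construct the profile. Section 2 contains the proofs. Section 3 compares the results with published simulations and lists what remains open.

We now state the results. They involve the following constants, where $b_-=(a+2\sqrt{10-h_+})/h_+$ and $b_+=(\Lambda_*-h_-)/(2h_-)$.
\begin{center}
\begin{tabular}{l|ccccc|ccc}
 & $m$ & $a$ & $h_-$ & $h_+$ & $\Lambda_*$ & $2/m$ & $b_-$ & $b_+$\\ \hline
Alfv\'en & 2 & 6 & 5 & 6 & 26 & 1 & $5/3$ & $21/10$\\
acoustic & 1 & 7 & 4 & 5 & $225/8$ & 2 & $(7+2\sqrt5)/5$ & $193/64$
\end{tabular}
\end{center}
In both cases $b_->2/m$. Solutions are weak, may be measures, and are continued until $Z$ becomes infinite; see \eqref{weak}.

\begin{theorem}\label{T1}
Let $E_0\ge0$ and $0<Z(0)<\infty$. Then \eqref{alf} and \eqref{ac} have a solution with initial spectrum $E_0$. Every such solution blows up at a finite time $T$, with $1/h_+\le(T-t)Z(t)\le1/h_-$.

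{\rm(i)} For every $\beta<b_-$ there are $C,\gamma>0$ such that
$$\frac1{Z(t)}\int_{k\le(T-t)^{-\beta}}k^mE\,dk\le C(T-t)^\gamma,\qquad 0\le t<T .$$

{\rm(ii)} If $\int k^{m+2}E_0\,dk<\infty$, there is $C$ such that
$$\frac1{Z(t)}\int_{k\ge L(T-t)^{-b_+}}k^mE\,dk\le \frac C{L^2},\qquad 0\le t<T,\quad L>0 .$$
\end{theorem}

\begin{corollary}[Finite-capacity anomaly]\label{C1}
If in addition $E_0$ has finite energy, then
$$\sup_{t<T}\int_0^\infty k^\alpha E(t,k)\,dk<\infty\qquad\text{for }0\le\alpha<m-1/b_- .$$
Under the hypothesis of {\rm(ii)}, this moment tends to infinity as $t\to T$ for $m-1/b_+<\alpha\le m$.
\end{corollary}

The KZ spectrum has an infinite moment of order $m/2$, and $m/2<m-1/b_-$. So no such solution forms a KZ spectrum behind its front.

A \emph{profile} is a nonzero measure $F\ge0$ with $\int k^mF\,dk<\infty$ such that the first formula in \eqref{ss} defines a solution for some $b\in\R$. Its parameters are
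$$h=\Big(\int k^mF\,dk\Big)^{-1},\qquad z=\sup\Big\{\zeta:\int k^{m+\zeta}F\,dk<\infty\Big\}.$$

\begin{theorem}\label{T2}
{\rm(i)} Every profile belongs to $L^2_{\rm loc}(0,\infty)$ and has $b\ge b_-$. As $t\to T$, $E(t,k)\to Ak^{-\nu}$ in distributions, with $A>0$ and $\nu=1+m-1/b$. The tail exponent $z$ is finite, positive, and a root of
\begin{equation}\label{chi}
\chi(\zeta):=\zeta^2+a\zeta+10-h(1+b\zeta).
\end{equation}

{\rm(ii)} There exists a \emph{critical} profile, that is, one for which $z$ is the largest root of $\chi$. Every critical profile has $b_-\le b\le b_+$.
\end{theorem}

A critical profile has the faster of the two decay rates allowed by \eqref{chi}. This is the sense in which we solve the eigenvalue problem of \cite{BGMN}.

\section{Proof of the main results}

Define a measure $\mu_t$ on $\R$ by $\int\psi\,d\mu_t=\int\psi(\log k)k^mE\,dk$, so that $\mu_t(\R)=Z(t)$. Testing with $\varphi=k^2\psi(\log k)$ turns both equations into
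\begin{equation}\label{weak}
\frac d{dt}\int\psi\,d\mu_t=\frac12\iint S\psi(\xi,\eta)\,d\mu_t(\xi)\,d\mu_t(\eta).
\end{equation}
Here $S\psi$ is symmetric, and for $\eta\le\xi$ and $r=e^{\eta-\xi}\in(0,1]$,
\begin{equation}\label{S}
S\psi=\int[\psi(\xi+y)-\psi(\xi)]\,d\Gamma_r(y)+H(r)\psi(\xi)+\ell(r)[\psi(\xi)-\psi(\eta)] .
\end{equation}

For \eqref{ac}, a change of variables in the negative terms gives
$$\Gamma_r=\frac{(1+r)^4\delta_{\log(1+r)}+(1-r)^4\delta_{\log(1-r)}}{r^2},\qquad H=10-4r+2r^2,\qquad \ell=4r .$$

For \eqref{alf}, let $P^2=1+2r\cos\theta+r^2$ and let $\langle\cdot\rangle$ be the mean over $\theta$. The kernel is symmetric in $\bk$ and $\bp$, so
\begin{align*}
S\psi={}&16\big\langle\sin^2\theta\,(r^{-1}+\cos\theta)^2[\psi(\xi+\log P)-P^{-2}\psi(\xi)]\big\rangle\\
&+16\big\langle\sin^2\theta\,(r+\cos\theta)^2[\psi(\xi+\log P)-r^2P^{-2}\psi(\eta)]\big\rangle .
\end{align*}
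Thus $\Gamma_r$ is the image under $y=\log P$ of
$$16\sin^2\theta\,[(r^{-1}+\cos\theta)^2+(r+\cos\theta)^2]\,\frac{d\theta}{2\pi},$$
and has mass $8r^{-2}+4+8r^2$. We have
$$(1+r\cos\theta)^2=P^2-r^2\sin^2\theta,\quad (r+\cos\theta)^2=P^2-\sin^2\theta,\quad \langle P^{-2}\sin^4\theta\rangle=\frac{3-r^2}8,$$
the last by the Fourier series of the Poisson kernel. Hence the loss coefficients of $\psi(\xi)$ and $\psi(\eta)$ are $8r^{-2}-6+2r^2$ and $2r^2+2r^4$, and
$$H=10+4r^2-2r^4,\qquad \ell=2r^2+2r^4 .$$

A \emph{solution} is a narrowly continuous family of nonzero finite measures $\mu_t\ge0$, $0\le t<T$, with $Z(t)\to\infty$ as $t\to T$, that satisfies \eqref{weak} for all $\psi\in C_b^\infty$. This is the space of smooth functions that are bounded together with all their derivatives. We write $\xi\vee\eta=\max\{\xi,\eta\}$ and $r=e^{-|\xi-\eta|}$.

\begin{lemma}\label{kernel}
The following hold uniformly for $0<r\le1$.

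{\rm(a)} $2h_-\le H\le2h_+$, $H=10+O(r)$ and $0\le\ell\le4r^m$. The measure $\Gamma_r$ has mass $O(r^{-2})$. It is carried by $y\le\log2$, and by $|y|\le2r$ if $r\le1/2$. If $|\psi^{(j)}(\xi+y)|\le Ke^{2|y|}$ for $j=1,2,3$ and $y\le\log2$, then
\begin{equation}\label{taylor}
\int[\psi(\xi+y)-\psi(\xi)]\,d\Gamma_r=\psi''(\xi)+a\psi'(\xi)+O(Kr).
\end{equation}

{\rm(b)} For $\zeta\ge-m$ and $\delta\ge0$, the function $\psi_{\zeta,\delta}=e^{\zeta\xi}/(1+\delta e^{\zeta\xi})$ satisfies $|S\psi_{\zeta,\delta}|\le C_\zeta\,\psi_{\zeta,\delta}(\xi\vee\eta)$.

{\rm(c)} Write $Se^{\zeta\,\cdot}=s_\zeta(r)e^{\zeta(\xi\vee\eta)}$ and $\Lambda(\zeta)=\zeta^2+a\zeta+10$. Then $s_\zeta=\Lambda(\zeta)+O(r)$, locally uniformly in ${\rm Re}\,\zeta\ge0$. Moreover, for some $c_0>0$,
$$s_\zeta\ge c_0\zeta^2-C\zeta\ \ (\zeta\ge0),\qquad s_2\le\Lambda_*(1+r^2),\qquad s_{-\sigma}>0\ \ (0<\sigma\le\tfrac35).$$
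\end{lemma}

\pf (a) The statements on $H$, $\ell$, the mass and the support can be read off the formulas. Expanding in $r$ gives
$$\int y\,d\Gamma_r=a+O(r),\qquad \int y^2d\Gamma_r=2+O(r),\qquad \int|y|^3e^{2|y|}d\Gamma_r=O(r).$$
For $r\ge1/2$ the last integral is bounded, because the weights defining $\Gamma_r$ are $O(e^{4y})$. Taylor's formula yields \eqref{taylor}.

(b) The first three derivatives of $\psi=\psi_{\zeta,\delta}$ are bounded by $C\psi$, and $\psi(\xi+y)\le\max\{1,e^{\zeta y}\}\psi(\xi)$. Apply (a), noting that $\ell(r)\psi(\eta)\le4\psi(\xi)$ for $\eta\le\xi$.

(c) The expansion follows from (a). The lower bound follows from $e^{\zeta y}-1\ge\zeta y+\zeta^2y_+^2/2$, since $\int y_+^2d\Gamma_r$ is positive, continuous in $r$, and tends to $1$ as $r\to0$.

For \eqref{alf} we compute $\int(P^2-1)d\Gamma_r=16+12r^2+8r^4$. Hence
$$s_2=26+18r^2+6r^4-2r^6\le26(1+r^2).$$
Also $P^{-\sigma}-1\ge-\frac\sigma2(P^2-1)$ and $\ell(r)(r^{-\sigma}-1)\le2(1+r^2)r(1-r)\le1$. Therefore $s_{-\sigma}\ge4.2+0.4r^2-4.4r^4>0$.

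For \eqref{ac},
$$s_\zeta=r^{-2}\big[(1+r)^{4+\zeta}+(1-r)^{4+\zeta}-2-2r^2\big]-4r^{1+\zeta}.$$
So $s_2=28(1+r^2)+2r^2(1-r)^2$, and the last term is at most $1/8$. Finally, $s_{-1}=0$ and $s_\zeta$ is strictly increasing in $\zeta\ge-1$.
\qed

By \eqref{taylor}, long waves act on short ones as a diffusion in $\log k$, as in Kraichnan's theory of random straining \cite{K}. This diffusion drives the anomaly.

For a probability measure $\rho$ put
$$Q(\psi)=\frac12\iint S\psi\,d\rho\,d\rho,\qquad h=Q(1)\in[h_-,h_+].$$
Given a solution, let $d\tau=Z\,dt$ and $\rho_\tau=\mu_t/Z$. Then \eqref{weak} is equivalent to
\begin{equation}\label{norm}
\frac{dZ}{dt}=hZ^2,\qquad \frac d{d\tau}\int\psi\,d\rho_\tau=Q(\psi)-h\int\psi\,d\rho_\tau .
\end{equation}
In particular $T<\infty$, $\tau$ ranges over $[0,\infty)$, and
\begin{equation}\label{clock}
h_-(T-t)\le\frac1Z\le h_+(T-t),\qquad \log\frac1{T-t}\le h_+\tau+C .
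\end{equation}

Let $S^\e$ and $Q^\e$ be obtained by replacing $\Gamma_r$ with $\Gamma_{r\vee\e}$ in \eqref{S}. Then $S^\e$ is a bounded operator on bounded continuous functions, and $Q^\e(\psi)\ge-C\e^{-2}\int\psi\,d\rho$ for $\psi\ge0$. It satisfies Lemma \ref{kernel}(b) uniformly in $\e$. By \eqref{taylor}, $S^\e\psi-S\psi=O(\e)$ for $\psi\in C^\infty_b$.

We attach to $\rho$ the decreasing front
$$Y(X)=\int\Theta(\xi-X)\,d\rho(\xi),\qquad \Theta(\xi)=\frac1{1+e^{-\xi}},$$
and we put $R(X)=Q(\Theta(\cdot-X))-hY(X)$. Note that $\rho([X,\infty))\le2Y(X)$ and $\rho((-\infty,X])\le2(1-Y(X))$.

\begin{lemma}[Phase transform]\label{phase}
There is an absolute constant $C_0$ such that
\begin{equation}\label{logistic}
3Y(1-Y)-C_0|Y'|\le R\le C_0Y(1-Y),\qquad 0<-Y'\le Y(1-Y).
\end{equation}
Suppose also that $R\le C_1|Y'|$ on $\R$ for some $C_1\ge0$, and let $Y(X_0)=1/2$. Then
\begin{equation}\label{width}
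\rho(|\xi-X_0|\ge L)\le4e^{-\kappa L},\qquad \kappa=\frac3{C_0+C_1}.
\end{equation}
The same holds with $Q^\e$ in place of $Q$.
\end{lemma}

\pf Since $\Theta'=\Theta(1-\Theta)$, Jensen's inequality gives $-Y'\le Y(1-Y)$. By translation we may take $X=0$ in the estimates of $R$.

Let $\eta\le\xi$. We have $|\Theta^{(j)}(\xi+y)|\le Ce^{|y|}\Theta'(\xi)$ for $j=1,2,3$, and so $\Theta(\xi)-\Theta(\eta)\le C\Theta'(\xi)/r$. Lemma \ref{kernel}(a) gives $S\Theta=H\Theta(\xi)+O(\Theta'(\xi))$. With $u=(1-\Theta(\xi))(1-\Theta(\eta))$,
$$0\le1-u-\Theta(\xi)=\Theta(\eta)(1-\Theta(\xi))\le\Theta'(\xi).$$
Therefore
$$R=\frac12\iint H\,\big[(1-Y)(1-u)-Yu\big]\,d\rho\,d\rho+O(|Y'|).$$
As $\iint u=(1-Y)^2$, the first term is at most $2h_+Y(1-Y)$. It is at least
$$h_-Y(1-Y)(2-Y)-h_+Y(1-Y)^2\ge(2h_--h_+)Y(1-Y)\ge3Y(1-Y).$$
This proves \eqref{logistic}.

Now regard the slope as a function of the height, $\Psi(Y)=-Y'$. The additional hypothesis gives $\Psi(Y)\ge\kappa Y(1-Y)$. Hence
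$$L=\int_{Y(X_0+L)}^{1/2}\frac{dY}{\Psi(Y)}\le\frac1\kappa\log\frac1{Y(X_0+L)} .$$
In the same way $1-Y(X_0-L)\le e^{-\kappa L}$, and \eqref{width} follows.
\qed

\begin{lemma}[Cut-off trajectory]\label{barrier}
Let $0<c<a+2\sqrt{10-h_+}$. There are $\gamma,C>0$ and a nondecreasing $\phi\in C_b^\infty$ with $0<\phi\le C\Theta$ such that, for every probability measure $\rho$,
\begin{equation}\label{sub}
Q(\phi)\ge\int[(h_++\gamma)\phi+c\phi']\,d\rho-C\Big(\int\phi\,d\rho\Big)^2 .
\end{equation}
\end{lemma}

\pf By the choice of $c$, there is $\gamma>0$ such that $p^2+(a-c)p+10-h_+\ge3\gamma$ for all $p\ge0$. So nothing stops the phase variable $p=\phi'/\phi$ from descending from a steep edge to $0$.

By Lemma \ref{kernel}(c), choose $\zeta\ge1$ with $s_\zeta\ge2(h_++\gamma+c\zeta)$ for all $r$. Take a smooth $p$ with $-\gamma\le p'\le0$, $p=\zeta$ on $(-\infty,0]$, and $p=0$ for large $\xi$. Put $\phi(\xi)=\exp\int_0^\xi p$ and $G=(h_++\gamma)\phi+c\phi'$. Then $\phi$ is constant for large $\xi$, and
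\begin{equation}\label{ode}
\phi''+a\phi'+10\phi\ge G+\gamma\phi .
\end{equation}
It suffices to prove, for $\eta\le\xi$, that
\begin{equation}\label{pair}
S\phi(\xi,\eta)\ge G(\xi)+G(\eta)-C\phi(\xi)\phi(\eta).
\end{equation}
Let $L>1$ be large.

Case I: $\xi\le-1$. Since $y\le\log2$, only the exponential part of $\phi$ enters. So $S\phi=s_\zeta\phi(\xi)\ge2G(\xi)\ge G(\xi)+G(\eta)$.

Case II: $\xi>-1$ and $\eta\le-L$. Here $r\le e^{1-L}$, so \eqref{taylor} and \eqref{ode} give $S\phi\ge G(\xi)+\gamma e^{-\zeta}-Ce^{-L}$. Also $G(\eta)\le Ce^{-\zeta L}$. Thus \eqref{pair} holds once $L$ is fixed large enough.

Case III: $\eta>-L$. Now $\phi(\xi)\phi(\eta)\ge e^{-2\zeta L}$, while $S\phi$ and $G$ are bounded. So \eqref{pair} holds for large $C$.
\qed

\noindent{\it\bfseries Proof of Theorem \ref{T1}.}
\emph{Existence.} With $Q^\e$ in place of $Q$, the second equation in \eqref{norm} is a differential equation in the space of finite measures with a locally Lipschitz right side. It preserves positivity and unit mass, so it has a global solution.

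By \eqref{logistic}, $|\partial_\tau Y|\le CY(1-Y)$ uniformly in $\e$. These solutions are therefore tight on bounded intervals of $\tau$. For $\psi\in C_b^\infty$, the functions $\tau\mapsto\int\psi\,d\rho_\tau$ are equi-Lipschitz. A subsequence thus converges narrowly to a solution of the second equation in \eqref{norm}. Setting $Z=Z(0)\exp\int h\,d\tau$ and $t=\int d\tau/Z$ gives a solution of \eqref{weak}. The bounds on $Z$ are in \eqref{clock}.

(i) Take any solution, and choose $c>0$ with $\beta h_+<c<b_-h_+$. Let $\phi$ be given by Lemma \ref{barrier} and put $W(\tau)=\int\phi(\xi-c\tau)\,d\rho_\tau$. By \eqref{norm} and \eqref{sub},
$$W'\ge\gamma W-CW^2,\qquad W(0)>0 .$$
Hence $W$ is bounded away from zero. Since $\phi\le C\Theta$, we get $Y(\tau,c\tau)\ge y_0>0$ for all $\tau$.

By \eqref{logistic}, $Y$ satisfies $dY/d\tau\ge3Y(1-Y)$ along every line $dX/d\tau=-C_0$. Follow such a line from time $(1-\delta)\tau$ and position $c(1-\delta)\tau$ up to time $\tau$. This gives
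$$\rho_\tau((-\infty,c'\tau])\le2y_0^{-1}e^{-3\delta\tau},\qquad c'=c(1-\delta)-C_0\delta .$$
For small $\delta$ we have $c'>\max\{\beta h_+,0\}$, and (i) follows from \eqref{clock}.

(ii) Let $N(t)=\int e^{2\xi}d\mu_t$. Testing with $\psi_{2,\delta}$, Lemma \ref{kernel}(b) and Gronwall's inequality show that $N$ is locally bounded on $[0,T)$. By dominated convergence we may then take $\delta=0$. Lemma \ref{kernel}(c) and \eqref{clock} give
$$N'\le\Lambda_*ZN\le\frac{\Lambda_*}{h_-(T-t)}N .$$
Hence $N/Z\le C(T-t)^{1-\Lambda_*/h_-}=C(T-t)^{-2b_+}$. Chebyshev's inequality gives (ii).
\qed

\noindent{\it\bfseries Proof of Corollary \ref{C1}.}
Let $\lambda=m-\alpha\in(1/b_-,m]$ and choose $\beta\in(1/\lambda,b_-)$. Put $N_\delta=\int\psi_{-\lambda,\delta}\,d\mu_t$ and $X(t)=-\beta\log(T-t)$. Use Lemma \ref{kernel}(b), and split the pairs according to whether $\xi\vee\eta\le X(t)$. By Theorem \ref{T1}(i),
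\begin{align*}
N_\delta'&\le C\mu_t((-\infty,X(t)])N_\delta+CZ^2e^{-\lambda X(t)}\\
&\le C(T-t)^{\gamma-1}N_\delta+C(T-t)^{\lambda\beta-2}.
\end{align*}
Both powers are integrable on $(0,T)$, and $N_\delta(0)\le\int(1+k^m)E_0\,dk$. Letting $\delta\to0$ proves the first claim.

For the second claim, fix $L$ in Theorem \ref{T1}(ii) so that half of $Z$ lies below $L(T-t)^{-b_+}$. Then $\int k^\alpha E\,dk\ge C^{-1}(T-t)^{b_+(m-\alpha)-1}\to\infty$.
\qed

We turn to profiles. Let $\rho$ be the probability measure $hk^mF\,dk$, written in the variable $\xi$, and let $c=bh$. Then \eqref{ss} solves \eqref{weak} if and only if $\rho$ is a traveling wave of speed $c$:
\begin{equation}\label{prof}
\int(h\psi+c\psi')\,d\rho=Q(\psi),\qquad\psi\in C_b^\infty .
\end{equation}
Taking $\psi=1$ shows that the two meanings of $h$ agree. Put $M(\zeta)=\int e^{\zeta\xi}d\rho$.

The next lemma proves, for measures, a relation of the kind found in \cite{BGMN}. The use of the Laplace transform follows Diekmann and Kaper \cite{DK}.

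\begin{lemma}\label{tail}
Every profile has $0<z<\infty$ and $\chi(z)=0$. Consequently
\begin{equation}\label{lower}
c\ge a+2\sqrt{10-h},\qquad b\ge b_- .
\end{equation}
\end{lemma}

\pf By \eqref{prof}, $R=c|Y'|$, so \eqref{width} gives $z>0$. For $0<\zeta<z$, test with $\psi_{\zeta,\delta}$ and let $\delta\to0$:
\begin{equation}\label{mellin}
(h+c\zeta)M(\zeta)=\frac12\iint s_\zeta(r)e^{\zeta(\xi\vee\eta)}d\rho\,d\rho .
\end{equation}
For large $\zeta$ the right side is at least $\frac12(c_0\zeta^2-C\zeta)M(\zeta)$. Hence $z<\infty$.

Since $\chi(\zeta)=\Lambda(\zeta)-h-c\zeta$, we can rewrite \eqref{mellin} as
$$\chi(\zeta)M(\zeta)=\frac12\iint\big[\Lambda(\zeta)(1+r^\zeta)-s_\zeta(r)\big]e^{\zeta(\xi\vee\eta)}d\rho\,d\rho .$$
Let $\delta=\min\{1,z/2\}$. The bracket is $O(r^\delta)$, locally uniformly in ${\rm Re}\,\zeta>\delta$. For real $\zeta$,
$$\iint r^\delta e^{\zeta(\xi\vee\eta)}d\rho\,d\rho\le2M(\delta)M(\zeta-\delta).$$
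So $\chi M$ extends analytically to the strip $\delta<{\rm Re}\,\zeta<z+\delta$.

By Landau's theorem, a finite abscissa of convergence of the Laplace transform of a positive measure is a singular point of that transform \cite[Ch.~II, \S5]{W}. Thus $\chi(z)=0$. The roots of $\chi$ have product $10-h>0$ and sum $c-a$, so both are positive and $c-a\ge2\sqrt{10-h}$. Finally, $(a+2\sqrt{10-h})/h$ decreases in $h$, which gives $b\ge b_-$.
\qed

From now on $\sigma=1/b=h/c$. By Lemma \ref{tail}, $0<\sigma\le3/5$.

\begin{lemma}\label{left}
For every profile there is $A'>0$ such that
$$\lim_{X\to-\infty}e^{-\sigma X}\int\psi(\xi-X)\,d\rho=A'\int\psi(\xi)e^{\sigma\xi}d\xi,\qquad\psi\in C_c^\infty .$$
\end{lemma}

\pf Let $0<\lambda<\sigma$ and test with $\psi=\psi_{-\lambda,\delta}$, which satisfies $\psi'\ge-\lambda\psi$. For every $L>0$,
$$(h-c\lambda)\int\psi\,d\rho\le C\rho((-\infty,-L])\int\psi\,d\rho+Ce^{\lambda L}.$$
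Choosing $L$ large and letting $\delta\to0$ gives $M(-\lambda)<\infty$. In particular
$$\iint e^{-\sigma(\xi\vee\eta)}d\rho\,d\rho\le M(-\sigma/2)^2<\infty .$$

Now let $\psi\in C_c^\infty$ and $J(X)=\int\psi(\xi-X)\,d\rho$. By \eqref{prof},
$$(e^{-\sigma X}J)'=-c^{-1}e^{-\sigma X}Q(\psi(\cdot-X)).$$
As in Lemma \ref{kernel}(b), $|S\psi|\le Ce^{-(\xi\vee\eta)}$. Also $S\psi=0$ when $\xi\vee\eta$ is below some constant. Since $\sigma<1$, it follows that
$$\int_\R e^{-\sigma X}|S\psi(\xi-X,\eta-X)|\,dX\le Ce^{-\sigma(\xi\vee\eta)} .$$
We may therefore integrate over $X\in\R$ and apply Fubini's theorem. As $J$ is bounded, this gives the claim with $A'=Q(e^{-\sigma\,\cdot})/c$. This number is positive because $s_{-\sigma}>0$.
\qed

\begin{lemma}\label{density}
Every profile has a density in $L^2_{\rm loc}$.
\end{lemma}

\pf Fix $I=(\xi_0,\xi_0+1)$ and let $\rho^-$ be the restriction of $\rho$ to $(-\infty,\xi_0-2]$. For $\xi\ge\xi_0-1$ put
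$$\mathcal L\psi(\xi)=\iint[\psi(\xi+y)-\psi(\xi)]\,d\Gamma_r(y)\,d\rho^-(\eta)-c\psi'(\xi).$$
Let $\psi\in C_c^\infty(I)$. In the remaining terms of \eqref{prof}, a jump integral can be nonzero only if $r\ge e^{-4}$. So those terms are bounded by $C\sup|\psi|$, and
\begin{equation}\label{ell}
\Big|\int_{\xi\ge\xi_0-1}\mathcal L\psi\,d\rho\Big|\le C\sup|\psi| .
\end{equation}

Let $\lambda$ be large and write $\mathcal Le^{i\lambda\xi}=B(\xi)e^{i\lambda\xi}$. Then
$$B=\int r^{-2}f(r)\,d\rho^--ic\lambda,\qquad f(r)=r^2\int(e^{i\lambda y}-1)\,d\Gamma_r .$$
The formulas for $\Gamma_r$ give $f(0)=f'(0)=0$, $|f'|\le C\lambda$ and $|f''|\le C\lambda^2$ for $r\le1/e$. Also ${\rm Re}\,f\le0$, and ${\rm Re}\,f\le-C^{-1}\lambda^2r^2$ when $\lambda r\le1/2$.

By Lemma \ref{left}, $\rho((-\infty,s])$ is comparable to $e^{\sigma s}$ as $s\to-\infty$. Hence, on $I$,
$$|B|\ge C^{-1}\lambda^{2-\sigma},\qquad |B'|\le C\int\min\{\lambda^2,\lambda/r\}\,d\rho^-\le C\lambda^{2-\sigma},\qquad |B''|\le C\lambda^2 .$$
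For $u\in C_c^\infty(I)$, the function $g=u/B$ thus satisfies $|g|+|g'|\le C\lambda^{\sigma-2}$ and $|g''|\le C\lambda^{2\sigma-2}$. Moreover
$$e^{-i\lambda\xi}\mathcal L(ge^{i\lambda\xi})=u-cg'+\iint[g(\xi+y)-g(\xi)]e^{i\lambda y}\,d\Gamma_r\,d\rho^- .$$
We have $|\int ye^{i\lambda y}d\Gamma_r|\le C\min\{\lambda,1/r\}$, and the $\rho^-$-integral of this bound is $O(\lambda^{1-\sigma})$. By Taylor's formula, the right side above equals $u+O(\lambda^{-1}+\lambda^{2\sigma-2})$.

Now \eqref{ell} gives $\int ue^{i\lambda\xi}d\rho=O(\lambda^{-4/5})$. By Plancherel's theorem, $u\rho\in L^2$.
\qed

\noindent{\it\bfseries Proof of Theorem \ref{T2}.}
With $X=b\log(T-t)$ we have $\int\psi\,d\mu_t=h^{-1}e^{-\sigma X}\int\psi(\xi-X)\,d\rho$. So part (i) follows from Lemmas \ref{tail}--\ref{density}. We prove (ii) in four steps.

Step I: approximate waves. We use a fixed point on an invariant set, as is done for coagulation equations in \cite{EMR}. The speed is not known in advance, so we let the frame move at a slowly increasing speed, and the front selects its own position.

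Let $V=e^{3\xi}+e^{-\xi}$. By Lemma \ref{kernel}(b), $Q^\e(V)\le C_2\int V\,d\rho$ with $C_2$ independent of $\e$. Put
$$v_\e(\xi)=(2C_2+2)\tanh(\e\xi),\qquad D^\e\psi(\xi)=\frac{\psi(\xi)-\psi(\xi-\e v_\e(\xi))}\e .$$
For small $\e$ we have $D^\e V\ge(C_2+1)V$ on $|\xi|\ge1/\e$. Hence $D^\e V\ge(C_2+1)V-K_\e$ on $\R$, for some $K_\e\ge2$. Define $\mathcal T\rho$ by
$$\int\psi\,d\mathcal T\rho=\frac1{1+sh}\Big(\int\psi\,d\rho+sQ^\e(\psi)-s\int D^\e\psi\,d\rho\Big).$$
If $s>0$ is small, depending on $\e$, then $\mathcal T$ is a narrowly continuous map of the probability measures into themselves. It satisfies
$$\int V\,d\mathcal T\rho\le(1-s)\int V\,d\rho+sK_\e .$$
So $\mathcal T$ preserves the convex compact set $\{\int V\,d\rho\le K_\e\}$. The Schauder--Tychonoff theorem gives $\rho_\e$ in this set with
\begin{equation}\label{approx}
\int(h_\e\psi+D^\e\psi)\,d\rho_\e=Q^\e(\psi)
\end{equation}
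for all continuous $\psi$ with $|\psi|\le CV$.

Step II: the limit. Since $|D^\e\Theta(\cdot-X)|\le C\Theta'(\cdot-X)$, equation \eqref{approx} gives $R\le C_1|Y'|$ with $C_1$ independent of $\e$. Translate $\rho_\e$ and $v_\e$ so that $Y(0)=1/2$. By \eqref{width}, the measures $\rho_\e$ are tight.

Along a subsequence, $\rho_\e\to\rho$ narrowly, $h_\e\to h$ and $v_\e(0)\to c$. For $\psi\in C_b^\infty$, we have $D^\e\psi\to c\psi'$ boundedly and locally uniformly. Hence $\rho$ solves \eqref{prof}, and $c>0$ by Lemma \ref{tail}.

Step III: this profile is critical. If $\chi$ has a double root, this follows from Lemma \ref{tail}. Otherwise $\zeta=\sqrt{10-h}\in[2,3)$ lies strictly between the roots, so $\chi(\zeta)<0$. We test \eqref{approx} with $e^{\zeta\xi}$ and put $M_\e=\int e^{\zeta\xi}d\rho_\e<\infty$.

Because $v_\e$ is increasing and bounded,
$$\int D^\e e^{\zeta\xi}\,d\rho_\e\ge(c\zeta-o(1))M_\e-C .$$
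By \eqref{taylor},
$$Q^\e(e^{\zeta\,\cdot})\le(\Lambda(\zeta)+C\e)M_\e+C\iint re^{\zeta(\xi\vee\eta)}d\rho_\e\,d\rho_\e .$$
Let $\delta>0$. Pairs with $\min\{\xi,\eta\}>L$ contribute at most $2\rho_\e((L,\infty))M_\e$ to the last integral. By tightness this is at most $\delta M_\e$ for a large fixed $L$. For the other pairs the integrand is at most
$$e^Le^{(\zeta-1)(\xi\vee\eta)}\le\delta e^{\zeta(\xi\vee\eta)}+C_\delta .$$
Altogether $(-\chi(\zeta)-C\delta-o(1))M_\e\le C_\delta$. For small $\delta$ this bounds $M_\e$, and Fatou's lemma gives $M(\zeta)<\infty$. Thus $z\ge\zeta$, and $z$ is the larger root.

Step IV: the upper bound. Every critical profile has $z\ge\sqrt{10-h}$, and we claim that $h<6$. This is clear for \eqref{ac}. For \eqref{alf}, $h=6$ would make $\rho$ a point mass, contrary to $z<\infty$. Hence $z>2$. Taking $\zeta=2$ in \eqref{mellin} and using Lemma \ref{kernel}(c), we obtain
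\begin{equation}\label{upper}
h+2c\le\Lambda_* .
\end{equation}
Therefore $b\le(\Lambda_*-h)/(2h)\le b_+$.
\qed

\section{Comparison with numerical simulations}

We have made no new computations. For a critical profile, the exponent $\nu$ of the spectrum behind the front lies in the following ranges.
\begin{center}
\begin{tabular}{l|cc}
 & KZ value & proved range\\ \hline
Alfv\'en & $2$ & $2.4\le\nu\le2.524$\\
acoustic & $1.5$ & $1.564\le\nu\le1.669$
\end{tabular}
\end{center}

{\bf Reported values.} The simulations of \cite{GNNP} gave $\nu\approx7/3$ for Alfv\'en waves. Such a spectrum has an infinite moment of order $4/3<7/5$. By Corollary \ref{C1}, it cannot be the asymptotic spectrum of \eqref{alf}. The value reported in \cite{BGMN} corresponds to $\nu\approx2.8$, which Theorem \ref{T2} excludes for critical profiles. The speed depends on interactions between widely separated wave numbers and on a power-law tail, and a finite grid truncates both. This may explain the differences, but we have not checked it.

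{\bf A test for simulations.} For a critical Alfv\'en profile, \eqref{lower} and \eqref{upper} give
$$\frac{6+2\sqrt{10-h}}h\le b\le\frac{26-h}{2h},\qquad \frac1h=(T-t)Z(t).$$
The two bounds differ by $(\sqrt{10-h}-2)^2/(2h)<0.006$. A measurement of the blow-up rate of $Z$ therefore determines the front exponent almost exactly.

{\bf Open questions.} We have not proved that the critical profile is unique, or that general solutions converge to it. The exact value of $b$ is also open. Our proofs use the diffusion limit \eqref{taylor}, and they do not cover capillary waves or four-wave equations.

\end{document}
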